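\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{hypothesis}{Hypothesis}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\wh{\widehat}
\def\wt{\widetilde}
\def\sA{\mathsf{A}}
\def\sL{\mathsf{L}}
\def\sM{\mathsf{M}}
\def\sN{\mathsf{N}}
\def\sP{\mathsf{P}}
\def\sW{\mathsf{W}}
\def\cD{\mathcal{D}}
\def\fD{\mathfrak{D}}
\def\one{\mathbf{1}}

\begin{document}

\title{On the Edwards polymer measure for symmetric L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the self-repelling polymer measure with formal Hamiltonian $\lambda\iint_{r<s<T}\delta_0(X_s-X_r)\,drds$ for all $\lambda,T>0$, where $X$ is a symmetric L\'evy process in $\R^d$ with characteristic exponent $\Psi$. The condition $\int(1+\Psi)^{-2}d\xi<\infty$ is shown to be necessary and sufficient for a counterterm linear in time to make the mollified partition functions equicontinuous. Under this condition the mollified measures are tight, and every limit point satisfies the Gibbs relation of the model. If the integral still converges with an extra factor $\log^2(2+\Psi)$, the limit is unique and independent of the mollifier. In particular, the polymer measure of the symmetric $\alpha$-stable process is obtained in the whole range $\alpha>d/2$ in which the process has double points. Earlier constructions cover $\alpha>2d/3$ and three-dimensional Brownian motion.
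\end{abstract}

\section{Introduction}

Edwards \cite{Edw} proposed to model a long polymer by a Brownian path that is penalized for its self-intersections. In dimension one the penalty is a finite random variable. In the plane it is infinite, and Varadhan \cite{Var} showed that it is enough to subtract its mean. In dimension three this no longer works. There the polymer measure was constructed by Westwater \cite{Wes1,Wes3}, who also proved that it is singular with respect to Wiener measure. Bolthausen \cite{Bol} found a shorter construction for small coupling, which Albeverio and Zhou \cite{AZ} extended to every coupling. A recent account of the subject is given in \cite{AKLN}.

We study this problem for a symmetric L\'evy process $X$ in $\R^d$ with $\E e^{i\xi\cdot X_t}=e^{-t\Psi(\xi)}$. Let $\gamma$ be a symmetric nonnegative tempered measure such that $\gamma(x)=\int e^{i\xi\cdot x}\mu(d\xi)$ in the sense of distributions, with $\mu$ a nonnegative tempered measure. The \emph{Edwards model} is the case
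\begin{equation}\label{edwards}
\gamma=\lambda\delta_0,\qquad \mu(d\xi)=\lambda(2\pi)^{-d}d\xi,\qquad \lambda>0.
\end{equation}
Let $p$ be a symmetric Schwartz probability density with $\wh p\ge0$. For $0<\e\le1$ put $p_\e=\e^{-d}p(\cdot/\e)$ and $\gamma_\e=\gamma*p_\e$. Writing $\mathbb P_T$ for the law of $X$ stopped at time $T$, define the probability measure
\begin{equation}\label{model}
\nu_T^\e=\frac{1}{Z_T^\e}\,e^{-H_T^\e}\,\mathbb P_T,\qquad H_T^\e=\iint_{0<r<s<T}\gamma_\e(X_s-X_r)\,drds .
\end{equation}
The problem is to pass to the limit $\e\to0$.

When $\Psi(\xi)=|\xi|^\alpha$, the process has double points exactly when $\alpha>d/2$ \cite{Tay}, so this is the range in which a nontrivial Edwards measure is expected. Subtracting the mean works for $\alpha>2d/3$; see Bass, Chen and Rosen \cite{BCR} and the references there. Chen and Rosen \cite{CR} treated the Riesz kernel $\gamma(x)=|x|^{-\sigma}$ in the same way for $\sigma<\min\{3\alpha/2,d\}$. In the remaining range $d/2<\alpha\le 2d/3$, the only case settled so far is, to our knowledge, $(d,\alpha)=(3,2)$. Power counting shows the difficulty. The term of order $\lambda^n$ in $\log Z_T^\e$ diverges when $n(2-d/\alpha)\le1$. Westwater's case therefore has two divergent terms, and their number is unbounded as $\alpha\downarrow d/2$. The corresponding range for the fractional $\Phi^4_3$ field was reached by Duch, Gubinelli and Rinaldi \cite{DGR} through stochastic quantization.

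We construct the Edwards measure in the whole range $\alpha>d/2$, and more generally under integral conditions on $\Psi$ that involve no scaling or heat kernel assumption. Hypothesis (I) is $\int(1+\Psi)^{-2}d\mu<\infty$. For every kernel $\gamma$ as above, it is necessary and sufficient for the existence of constants $\kappa_\e$ that make the functions $t\mapsto e^{\kappa_\e t}Z_t^\e$ equicontinuous, and it implies that the measures \eqref{model} are tight (Theorem \ref{thm:ren}). For the Edwards model under Hypothesis (I), every limit point satisfies the Gibbs relation in which two consecutive parts of the path interact through their intersection local time. Moreover, no limit point has independent increments (Theorem \ref{thm:gibbs}). Hypothesis (II) adds a factor $\log^2(2+\Psi)$ to the integral. Under it, $\nu^\e_T$ converges for all $\lambda$ and $T$, and the limit does not depend on $p$ (Theorem \ref{thm:unique}).

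The starting point is an idea of Song \cite{Song}, who proved that $\int_0^t\int_0^t|r-s|^{-\beta_0}\gamma(X_r-X_s)drds$ has all exponential moments as soon as it has a first moment. His argument, which builds on \cite{HNS,HHNT}, orders the interaction times and removes the interactions one by one with a maximum principle for functions of positive type. A term of order $n$ is then controlled by the $n$-th power of one spectral integral, whose high-frequency part is small. In our range the first moment of the Hamiltonian is infinite, so we apply this argument to other quantities, namely the coefficients of the lace expansion of Brydges and Spencer \cite{BS}. The spectral integral that appears is the mean interaction of two \emph{independent} paths. All divergences are absorbed in one constant, which never has to be computed. The bootstrap and the trigonometric estimates in this part are adapted from lattice models in high dimensions \cite{BCHSS,Sla,HHS}. A lace expansion for lattice walks in continuous time was given in \cite{BHH}.

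Two further ingredients identify the limit. The Gibbs relation comes from a contraction estimate for the possible loss of $L^2$ compactness in the joint law of three increments. For uniqueness, we show that two limit points agree at time scale $1/m$ up to an error smaller than any power of $1/m$, and we carry this agreement to time scale one by a resolvent identity. The short-time comparison uses an expansion in the interacting Green function up to order $\log m$. Expansions of this type go back to the skeleton inequalities of \cite{BFS,BF}, which Bovier, Felder and Fr\"ohlich \cite{BFF} used to prove tightness in the Brownian case.

Some questions are left open. We do not know whether the logarithm in Hypothesis (II) can be removed. We do not study singularity with respect to $\mathbb P_T$, and we do not compare our cutoff with the time cutoffs of \cite{Wes1,Bol}. For kernels other than \eqref{edwards} we prove only Theorem \ref{thm:ren}.

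Section \ref{sec:pre} fixes the notation and records the maximum principle. Section \ref{sec:ren} deals with the partition function and tightness. The Gibbs relation is proved in Section \ref{sec:gibbs}, and uniqueness in Section \ref{sec:unique}.

\section{Preliminaries}\label{sec:pre}

The function $\gamma_\e$ is nonnegative, bounded and Lipschitz, and its spectral measure $\mu_\e(d\xi)=\wh p(\e\xi)\mu(d\xi)$ is finite and at most $\mu$. For $m>0$ let
\[
Q_m=\frac1{m+\Psi},\qquad B(m)=\int Q_m^2\,d\mu,\qquad B_\e(m)=\int Q_m^2\,d\mu_\e .
\]
In this section and the next we mostly omit the superscript $\e$. Constants $C$ depend only on $d$, $\Psi$ and $\gamma$, unless a subscript indicates otherwise. We write $\sA[F]$ for the integral of $F$ against a measure $\sA$, and we call image measures ``laws'' whether or not they are normalized.

A \emph{path} is an element $\omega$ of the Skorokhod space $D([0,\infty),\R^d)$ with $\omega_0=0$, together with a duration $\tau\ge0$ from which on $\omega$ is constant. Its displacement and its occupation measures seen from the two ends are
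\[
x=\omega_\tau,\qquad \ell=\int_0^\tau\delta_{\omega_s}ds,\qquad \wt\ell=\int_0^\tau\delta_{\omega_s-x}\,ds .
\]
For two paths and $a\in\R^d$ let
\[
J^\e(a)=\iint\gamma_\e(a+y'-y)\,\wt\ell_1(dy)\,\ell_2(dy').
\]
If paths $\omega^1,\dots,\omega^n$ are concatenated, the interaction $J^\e_{ij}$ between the pieces $i<j$ is $J^\e(x_{i+1}+\dots+x_{j-1})$ evaluated at $(\omega^i,\omega^j)$. Denote by $\sA\circ\sA'$ the law of the concatenation under $\sA\otimes\sA'$, and by $\sA\star_\e\sA'$ its law under $e^{-J^\e_{12}}\sA\otimes\sA'$. The measures $\sW_t=e^{-H_t}\mathbb P_t$ have mass $Z_t$. Since $X$ has stationary independent increments,
\begin{equation}\label{semigroup}
\sW_{s+t}=\sW_s\star_\e\sW_t\le \sW_s\circ\sW_t .
\end{equation}

In particular $\log Z_t$ is subadditive, so $z_c=\lim_{t\to\infty} t^{-1}\log Z_t\in[-\infty,0]$ exists and $Z_t\ge e^{z_ct}$. Hence $\chi(z)=\int_0^\infty e^{-zt}Z_tdt$ is a smooth decreasing bijection from $(z_c,\infty)$ onto $(0,\infty)$. For $m>0$ define $z(m)$ by $\chi(z(m))=1/m$, and let
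\[
\sM_m=\int_0^\infty e^{-z(m)t}\,\sW_t\,dt,\qquad G_m=\text{the law of $x$ under }\sM_m .
\]
Both measures have mass $1/m$, and $G_m$ is symmetric. If a path is cut at the times $s_1<\dots<s_{n-1}$ into pieces $\omega^1,\dots,\omega^n$, then \eqref{semigroup} gives
\begin{equation}\label{cut}
\sM_m\Big[\int_{0<s_1<\dots<s_{n-1}<\tau}F(\omega^1,\dots,\omega^n)\,ds\Big]=\sM_m^{\otimes n}\Big[F\exp\Big(-\sum_{i<j}J_{ij}\Big)\Big].
\end{equation}
Differentiating $\chi(z(m))=1/m$ and using \eqref{cut} with $n=2$, we get
\begin{equation}\label{zprime}
\frac1{z'(m)}=m^2\,\sM_m[\tau]=m^2\,\sM_m^{\otimes2}[e^{-J_{12}}]\le1 .
\end{equation}

For $q=1,2$ put $\|f\|_{*q}=\sup_{\eta\in\R^d}\|f(\cdot+\eta)\|_{L^q(\mu_\e)}$, and let $D(m)=\|\wh G_m\|_{*2}^2$. The next two lemmas are the maximum principle and the moment estimate of \cite{Song}, in the form that we need.

\begin{lemma}\label{lem:max}
We have $\|Q_m\|_{*2}^2=B_\e(m)$.
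\end{lemma}
\begin{proof}
Since $Q_m^2=\int_0^\infty te^{-t(m+\Psi)}dt$,
\[
\int Q_m(\xi+\eta)^2\mu_\e(d\xi)=\int_0^\infty te^{-mt}\,\E\big[e^{i\eta\cdot X_t}\gamma_\e(X_t)\big]dt .
\]
This is largest at $\eta=0$ because $\gamma_\e\ge0$.
\end{proof}

\begin{lemma}\label{lem:mom}
For $m,m'>0$, $n\ge1$ and $a\in\R^d$,
\[
\sM_m\otimes\sM_{m'}[J(a)^n]\le \frac{(n!)^2}{mm'}\,\big(D(m)D(m')\big)^{n/2}.
\]
\end{lemma}
\begin{proof}
Order the $n$ integration times in each path, apply \eqref{cut}, and bound the exponentials by one. The two outermost pieces contribute $1/(mm')$. What remains of each of the $(n!)^2$ terms is at most
\[
\int\prod_{j=1}^n\big|\wh G_m(\xi_{\pi(j)}+\dots+\xi_{\pi(n)})\,\wh G_{m'}(\xi_{\pi'(j)}+\dots+\xi_{\pi'(n)})\big|\,\mu_\e^{\otimes n}(d\xi)
\]
for two permutations $\pi,\pi'$. Apply the Cauchy--Schwarz inequality. In the first factor integrate $\xi_{\pi(1)},\dots,\xi_{\pi(n)}$ in this order, each integral being at most $D(m)$. The second factor is treated in the same way.
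\end{proof}

We also need some facts about finite differences. For $k\in\R^d$ and a function $F$, write $F_\pm=F(\cdot\pm k)$, $\Delta_kF=\frac12(F_++F_-)-F$ and $\nabla_kF=\frac12(F_+-F_-)$. For $\psi\ge0$, the notation $F\prec\psi$ means that
\[
|\Delta_kF(\xi)|\le\psi(k)\quad\text{and}\quad|\nabla_kF(\xi)|^2\le4\psi(k)\psi(\xi)\qquad\text{for all }k,\xi\in\R^d .
\]
Such relations can be added, and they pass to pointwise limits. If $F$ is even and $F(0)=0$, then $F\prec\psi$ implies $|F|\le\psi$.

\begin{lemma}\label{lem:trig}
{\rm (i)} Let $F(k)=\int(1-\cos k\cdot x)f(x)\rho(dx)$ with $f$ real and $\rho\ge0$. If $\int(1-\cos k\cdot x)|f|\,d\rho\le\psi(k)$ for all $k$, then $F\prec\psi$. Moreover $\Psi\prec\Psi$.

{\rm (ii)} If $F>0$ and $g=1/F$, then
\begin{equation}\label{second}
-\Delta_kg=\tfrac12\,g\,(g_++g_-)\,\Delta_kF-g\,g_+g_-\,(\nabla_kF)^2 .
\end{equation}
If also $F\prec\psi$ and $\psi\le3F$, then $|\Delta_kg|\le\psi(k)\big[\frac12g(g_++g_-)+12g_+g_-\big]$.
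\end{lemma}
\begin{proof}
In (i) we have $\Delta_kF(\xi)=\int\cos(\xi\cdot x)(1-\cos k\cdot x)f\,d\rho$ and $\nabla_kF(\xi)=\int\sin(\xi\cdot x)\sin(k\cdot x)f\,d\rho$. Now use the Cauchy--Schwarz inequality and $\sin^2t\le2(1-\cos t)$. The claim about $\Psi$ follows from $\Psi(k)=\lim_{t\to0}t^{-1}\E[1-\cos k\cdot X_t]$. Identity \eqref{second} follows from $F_\pm=F+\Delta_kF\pm\nabla_kF$, and it implies the last bound.
\end{proof}

Finally, since $|\sin\sum t_i|\le\sum|\sin t_i|$,
\begin{equation}\label{cos}
1-\cos(t_1+\dots+t_n)\le n\sum_{i=1}^n(1-\cos t_i).
\end{equation}

\section{On the renormalization of the partition function}\label{sec:ren}

In this section $\gamma$ is a general kernel. We show that the following condition decides whether one counterterm, linear in time, is enough.

\begin{hypothesis}[I]
\[\int_{\R^d}\frac{\mu(d\xi)}{(1+\Psi(\xi))^2}<\infty .\]
\end{hypothesis}

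\begin{remark}
For the Edwards model, Hypothesis (I) says that the resolvent of $X$ has a square integrable density. If $\Psi(\xi)=|\xi|^\alpha$, it reads $\alpha>d/2$ for the Edwards model, and $\sigma<2\alpha$ for $\gamma(x)=|x|^{-\sigma}$ with $0<\sigma<d$. In general, $B(m)$ is the mean interaction of two independent copies of $X$, each killed at rate $m$. So here, as in \cite{Song}, a first moment decides the question.
\end{remark}

\begin{theorem}\label{thm:ren}
Hypothesis (I) holds if and only if there are real numbers $\kappa_\e$ such that
\begin{equation}\label{ren}
\lim_{t\downarrow0}\ \sup_{0<\e\le1}\big|e^{\kappa_\e t}Z_t^\e-1\big|=0 .
\end{equation}
In that case the $\kappa_\e$ can be chosen so that, for every $T>0$, the functions $e^{\kappa_\e t}Z^\e_t$ are equicontinuous on $[0,T]$ and lie between two positive constants independent of $\e$. Moreover $\{\nu_T^\e:0<\e\le1\}$ is tight.
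\end{theorem}

\begin{proof}
Let $a_0=1/2000$. Proposition \ref{prop:lace} below shows that, whenever $B_\e(m)\le a_0$,
\begin{equation}\label{key}
1+\tfrac13B_\e(m)\le z'(m)\le2,\qquad 0<\wh G_m\le2Q_m,\qquad \int(1-\cos k\cdot x)\,G_m(dx)\le\frac{2\Psi(k)}{m^2}.
\end{equation}

{\bf Step 1.} Assume \eqref{ren}. By submultiplicativity, $e^{\kappa_\e t}Z_t\le2^{1+t/t_0}$ for some $t_0>0$ independent of $\e$. Hence $v\chi(v-\kappa_\e)\to1$ as $v\to\infty$, uniformly in $\e$. Since $\chi$ is decreasing, $(z(m)+\kappa_\e)/m\to1$, and so $(z(2m)-z(m))/m\to1$, uniformly in $\e$ as $m\to\infty$.

If Hypothesis (I) fails, then Fatou's lemma gives $B_\e(m)\to\infty$ as $\e\to0$, for each $m$. So for small $\e$ there are $m_\e\to\infty$ with $B_\e(m_\e)=a_0$. On $[m_\e,2m_\e]$ we have $a_0/4\le B_\e\le a_0$, and thus $z'\ge1+a_0/12$. This is a contradiction.

{\bf Step 2.} Now assume Hypothesis (I). For $m\ge1$ and $K>0$,
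\[
B(m)\le m^{-2}\mu(|\xi|\le K)+\int_{|\xi|>K}(1+\Psi)^{-2}d\mu ,
\]
so $B(m)\to0$ as $m\to\infty$. Fix $m_0\ge1$ with $B(m_0)\le a_0$. This choice does not involve $p$. Put
\begin{equation}\label{defP}
\kappa_\e=-z(m_0),\qquad \sP_t=e^{\kappa_\e t}\sW_t,\qquad\zeta(t)=\sP_t[1],\qquad u(m)=z(m)-z(m_0).
\end{equation}
For $m\ge m_0$ we have $\sM_m=\int_0^\infty e^{-u(m)t}\sP_tdt$ and $m-m_0\le u(m)\le2m$. With $m_t=\max\{m_0,1/t\}$ it follows that
\begin{equation}\label{intP}
\int_0^t\sP_s\,ds\le e^2\,\sM_{m_t}.
\end{equation}
By \eqref{semigroup}, $\zeta(t)^{1/2}\le\frac12(\zeta(s)+\zeta(t-s))$. Averaging over $s\in[0,t]$ and using \eqref{intP}, we find
\begin{equation}\label{upper}
\zeta(t)\le e^4\min\{1,(m_0t)^{-2}\}.
\end{equation}

By \eqref{semigroup}, \eqref{intP} and \eqref{upper}, the measures $\sP_t[\ell]$ and $\sP_t[\wt\ell]$ are at most $CG_{m_t}$. Put $\beta(t)=B(m_t)^{1/2}$, so that $\beta\le1$ and $\beta(0+)=0$. For every $\eta\in(0,1]$ and $a\in\R^d$,
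\begin{equation}\label{first}
\sP_s\otimes\sP_t[J^\eta(a)]\le C\int\wh G_{m_s}\wh G_{m_t}\,d\mu_\eta\le C\beta(s)\beta(t).
\end{equation}
Taking $\eta=\e$, we obtain in total variation norm
\begin{equation}\label{tv}
\|\sP_{s+t}-\sP_s\circ\sP_t\|=\zeta(s)\zeta(t)-\zeta(s+t)\le C\beta(s)\beta(t).
\end{equation}
Since $\int_0^\infty\zeta=1/m_0$, \eqref{upper} provides an $L$, independent of $\e$, with $\int_0^L\zeta\ge1/(2m_0)$. Integrating \eqref{tv} over $s\in[0,L]$ gives $|\zeta(t)-1|\le C(t+\beta(t))$. This proves \eqref{ren}, and equicontinuity then follows from \eqref{tv}. By Jensen's inequality and \eqref{first}, $\zeta(2t)\ge\zeta(t)^2\exp(-C/\zeta(t)^2)$. So the lower bound for small $t$ extends to $[0,T]$.

{\bf Step 3.} Cut $\sP_t$ at a time $s$, use \eqref{cos}, and average over $s\in[0,t]$. By \eqref{intP} and \eqref{key},
\[
\sP_t[1-\cos k\cdot x]\le\frac Ct\int_0^t\sP_s[1-\cos k\cdot x]\,ds\le\frac{C\Psi(k)}{t\,m_t^2}\le Ct\,\Psi(k).
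\]
Averaging over $|k|\le1$ gives $\sP_t[1\wedge|x|^2]\le Ct$. By \eqref{semigroup} and \eqref{upper}, for $r\le s\le t$,
\begin{gather}
\sP_T[1-\cos k\cdot(\omega_s-\omega_r)]\le C(s-r)\Psi(k),\label{incr}\\
\sP_T\big[(1\wedge|\omega_s-\omega_r|^2)(1\wedge|\omega_t-\omega_s|^2)\big]\le C(t-r)^2.\notag
\end{gather}
The first bound gives tightness of the one-dimensional marginals and uniform stochastic continuity. Together with these two properties, the second bound is Chentsov's criterion for tightness \cite[Theorems 3.8.6 and 3.8.8]{EK}. As $\nu_T^\e=\sP_T/\zeta(T)$, the theorem follows.
\end{proof}

It remains to prove \eqref{key}. The following proposition does not assume Hypothesis (I).

\begin{proposition}\label{prop:lace}
Suppose $B_\e(m)\le a_0$. Then $1/\wh G_m=m+\Psi+\Phi$, where
\[
\Phi=\sum_{N\ge1}(-1)^N\Phi_N,\qquad\Phi_N(k)=\int(1-\cos k\cdot x)\,\Pi_N(dx).
\]
Here $\Pi_N$ is the law of $x_1+\dots+x_{2N-1}$ under
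\begin{equation}\label{lace}
\prod_{j=1}^N\gamma_\e(x_{2j-2}+x_{2j-1}+x_{2j})\,\exp\Big(-\sum_{(i,j)\in E_N}J_{ij}\Big)\,\sM_m^{\otimes(2N-1)},
\end{equation}
where $x_0=x_{2N}=0$ and $E_N$ is a set of pairs that depends only on $N$. Furthermore
\begin{equation}\label{Phibound}
\Phi_N\le65N^2(4B_\e(m))^N\Psi,\qquad\Phi\prec\tfrac14\Psi,
\end{equation}
and \eqref{key} holds.
\end{proposition}

\begin{proof}
{\bf Step 1.} We derive the expansion. Fix a path and let $w(r,s)=\gamma_\e(\omega_s-\omega_r)$,
\[
K[a,b]=\exp\Big(-\iint_{a<r<s<b}w\Big),\qquad U(a,b,c)=\exp\Big(-\int_a^b dr\int_b^c ds\,w\Big).
\]
Differentiating $K[a,t]$ in $a$ gives $K[0,t]=1-\iint_{0<s_0<s_1<t}w(s_0,s_1)K[s_0,t]$. Differentiating $U$ in its last argument gives
\begin{align*}
K[s_{j-1},t]={}&K[s_{j-1},s_j]K[s_j,t]\\
&-K[s_{j-1},s_j]\int_{s_{j-1}}^{s_j}\!dr_{j+1}\int_{s_j}^t\!ds_{j+1}\,w(r_{j+1},s_{j+1})\,U(s_{j-1},s_j,s_{j+1})\,K[s_j,t].
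\end{align*}
Insert the second identity with $j=1$ into the first, and continue to expand the factor $K[s_j,t]$ under the new integral. The $N$-th term and the $N$-th remainder are at most $\gamma_\e(0)^Nt^{2N}/(2N)!$. Therefore
\[
K[0,t]=1+\sum_{N\ge1}(-1)^N\iint_{0<s_0<s_N<t}I_N[s_0,s_N]\,K[s_N,t]\,ds_0ds_N,
\]
where
\[
I_N[s_0,s_N]=\int\prod_{j=1}^Nw(r_j,s_j)K[s_{j-1},s_j]\prod_{j=1}^{N-1}U(s_{j-1},s_j,s_{j+1}).
\]
The last integral is over the intermediate times in
\[
s_0=r_1<r_2<s_1<r_3<s_2<\dots<r_N<s_{N-1}<s_N .
\]
Let $\Pi_N(dx)=\int_0^\infty e^{-z(m)t}\,\E[I_N[0,t];X_t\in dx]\,dt$. Cutting the path at the intermediate times gives the description \eqref{lace}.

Put $c(t)=\sW_t[e^{ik\cdot x}]$ and $\pi(t)=\sum_N(-1)^N\E[I_N[0,t]e^{ik\cdot X_t}]$. By independence of increments, $c=e^{-\Psi(k)\,\cdot}+e^{-\Psi(k)\,\cdot}*\pi*c$, with convolution in time. Thus $c(0)=1$ and $c'=-\Psi(k)c+\pi*c$. Suppose that $\sum_N\Pi_N(\R^d)<\infty$. Then $e^{-z(m)t}c(t)$ and its derivative are integrable, and integrating the derivative gives
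\[
\Big(z(m)+\Psi(k)-\sum_N(-1)^N\wh\Pi_N(k)\Big)\wh G_m(k)=1 .
\]
At $k=0$ the bracket equals $m$. This eliminates $z(m)$ and yields $1/\wh G_m=m+\Psi+\Phi$.

{\bf Step 2.} We remove the interactions one at a time. Write $G=G_m$ and $D=D(m)$. Let $g_1,\dots,g_{2N-1}$ be finite symmetric measures, all equal to $G$ except possibly $g_i$. Then
\[
\int\prod_{j=1}^N\gamma_\e(x_{2j-2}+x_{2j-1}+x_{2j})\prod_lg_l(dx_l)
=\int\prod_{j=1}^N\wh g_{2j-1}(\xi_j)\prod_{j=1}^{N-1}\wh g_{2j}(\xi_j+\xi_{j+1})\,\mu_\e^{\otimes N}(d\xi).
\]
Take absolute values. Integrate $\xi_1,\xi_2,\dots$ from the left and $\xi_N,\xi_{N-1},\dots$ from the right, until only the variables of $\wh g_i$ remain. Each of these integrals contains two translates of $\wh G$, so it is at most $D$. If $i$ is odd, we are left with $\int|\wh g_i|d\mu_\e$. If $i$ is even, we are left with
\[
\iint|\wh G(\xi)\,\wh g_i(\xi+\xi')\,\wh G(\xi')|\,\mu_\e(d\xi)\mu_\e(d\xi')\le D\|\wh g_i\|_{*1},
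\]
where we used $2|\wh G(\xi)\wh G(\xi')|\le\wh G(\xi)^2+\wh G(\xi')^2$. In both cases the whole integral is at most $D^{N-1}\|\wh g_i\|_{*1}$.

The Fourier transform of $(1-\cos k\cdot x)G(dx)$ is $-\Delta_k\wh G$. Bounding the exponential in \eqref{lace} by one and using \eqref{cos}, we conclude that
\begin{equation}\label{diagram}
\Pi_N(\R^d)\le\frac{\gamma_\e(0)}mD^{N-1},\qquad\Phi_N(k)\le4N^2D^{N-1}\|\Delta_k\wh G\|_{*1}.
\end{equation}

{\bf Step 3.} Let $\overline\Phi=\sum_N\Phi_N$. In the interval $\{m>0:B_\e(m)\le a_0\}$, consider the set $S$ of those $m$ for which
\[
D(m)\le\tfrac12\qquad\text{and}\qquad f(m):=\sup_k\frac{\overline\Phi(k)}{m+\Psi(k)}\le\tfrac12 .
\]
The measures $G_m$ and $\Pi_N$ are continuous in $m$ in total variation, and $\mu_\e$ is finite. So $D$ is continuous, and by \eqref{diagram} $f$ is continuous on $\{D<1\}$. Thus $S$ is closed in the interval. It contains all large $m$, because $D(m)\le\gamma_\e(0)/m^2$.

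Let $m\in S$. By Step 1, $F=1/\wh G\ge\frac12(m+\Psi)$. Lemma \ref{lem:max} then gives $D\le4B_\e(m)$. With $\psi=\Psi+\overline\Phi$ we have $F\prec\psi$ and $\psi\le3F$, so Lemma \ref{lem:trig} gives $\|\Delta_k\wh G\|_{*1}\le13D\psi(k)$. By \eqref{diagram},
\[
\Phi_N\le52N^2(4B_\e(m))^N(\Psi+\overline\Phi).
\]
Since $52\sum_NN^2(4a_0)^N\le\frac15$, summing over $N$ gives $\overline\Phi\le\frac14\Psi$. Hence $D\le4a_0$ and $f\le\frac14$ on $S$, and $S$ is also open. It is therefore the whole interval. This proves \eqref{Phibound}. It follows that $\frac23Q_m\le\wh G\le2Q_m$ and that $\wh G(0)-\wh G(k)\le2\Psi(k)/m^2$.

{\bf Step 4.} We estimate $z'$. By \eqref{zprime} and Lemma \ref{lem:mom}, $1/z'(m)\ge1-D\ge\frac12$. For the other direction, \eqref{cut} gives
\[
\sM_m^{\otimes2}[J_{12}]=\sM_m^{\otimes4}\big[\gamma_\e(x_2+x_3)e^{-J_{12}-J_{34}}\big]\ge\sM_m^{\otimes4}\big[\gamma_\e(x_2+x_3)(1-J_{12}-J_{34})\big].
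\]
Cutting once more in the two negative terms, we get
\[
m^2\sM_m^{\otimes2}[J_{12}]\ge\int\wh G^2d\mu_\e-2\iint\wh G(\eta)\wh G(\xi+\eta)\wh G(\xi)^2\mu_\e(d\eta)\mu_\e(d\xi)\ge\tfrac49B_\e(m)-2D^2 .
\]
Now $e^{-J}\le1-J+J^2/2$ and Lemma \ref{lem:mom} give
\[
1/z'(m)\le1-\tfrac49B_\e(m)+4D^2\le1-\tfrac13B_\e(m).\qedhere
\]
\end{proof}

\section{Edwards measure}\label{sec:gibbs}

From now on $\gamma=\lambda\delta_0$ and Hypothesis (I) holds. We restore the superscript $\e$, and symbols without it refer to limits. Norms $\|\cdot\|_q$ are taken with respect to Lebesgue measure. By \eqref{key}, for $m\ge m_0$ the measure $G_m^\e$ has a density, denoted by the same symbol, and
\begin{equation}\label{bm}
\|G^\e_m\|_2\le b_m,\qquad\text{where}\quad\lambda b_m^2=4B(m)\le4a_0 .
\end{equation}

\subsection{Definition of the limiting interaction}

\begin{definition}
A \emph{limit family} is a family of finite measures $(\sP_t)_{t\ge0}$ such that, along some sequence $\e\to0$, the measures $\sP^\e_t$ of \eqref{defP} converge weakly to $\sP_t$ for every $t$. We write $\nu_t=\sP_t/\sP_t[1]$.
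\end{definition}

Every sequence $\e\to0$ has a subsequence that defines a limit family. Indeed, by \eqref{incr} no limit point of $\sP_t^\e$ has a fixed discontinuity, so weak convergence is equivalent to convergence of the finite-dimensional distributions. By \eqref{ren}, \eqref{tv} and \eqref{incr}, the functions $t\mapsto\sP_t^\e[\exp(i\sum_jk_j\cdot\omega_{t_j})]$ are equicontinuous. It is therefore enough to extract a subsequence that converges for rational $t$.

Fix a limit family, and let $\e\to0$ along its sequence. For $v\ge0$ put $\sN_v=\int_0^\infty e^{-vt}\sP_tdt$. By \eqref{upper} and dominated convergence, $\sN_0[1]=1/m_0$, and for $m\ge m_0$ the numbers $u^\e(m)$ converge to the solution $u(m)$ of $\sN_{u(m)}[1]=1/m$. Let $\sM_m=\sN_{u(m)}$, and let $G_m$ be the law of $x$ under $\sM_m$. Then $\wh G_m^\e\to\wh G_m$ pointwise, with the bound $2Q_m\in L^2$. By Plancherel's theorem and Scheff\'e's lemma,
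\begin{equation}\label{Gconv}
G_m^\e\to G_m\quad\text{in }L^1\cap L^2 .
\end{equation}

Let $G_{m,n}$ be the joint law of the $n$ increments of $\omega$ between the times $0<s_1<\dots<s_{n-1}<\tau$ under $\sM_m(d\omega)ds$. Define $G^\e_{m,n}$ in the same way. By \eqref{cut}, $G_{m,n}^\e\le(G_m^\e)^{\otimes n}$. By \eqref{semigroup}, \eqref{upper} and dominated convergence, $G^\e_{m,n}\to G_{m,n}$ weakly as measures. Hence the convergence also holds weakly in $L^2$, and $G_{m,n}\le G_m^{\otimes n}$.

The measure $\sM_m[\delta_x\otimes\ell^{\otimes r}]$ has the density
\begin{equation}\label{rho}
\rho_{m,r}(x;y_1,\dots,y_r)=\sum_\pi G_{m,r+1}\big(y_{\pi(1)},y_{\pi(2)}-y_{\pi(1)},\dots,x-y_{\pi(r)}\big),
\end{equation}
where the sum is over permutations. We define $\rho^\e_{m,r}$ likewise. It follows that
\begin{equation}\label{occ}
\big\|\sM_m[\ell^{\otimes r}]\big\|_2\le\frac{r!\,b_m^r}m,\qquad\big\|\sM_m[\wt\ell^{\,\otimes r}]\big\|_2\le\frac{r!\,b_m^r}m .
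\end{equation}
Similarly, cutting $\sP_t^\e$ at $r$ times and using \eqref{upper} bounds the $L^2$ norms of $\sP_t^\e[\ell^{\otimes r}]$ and $\sP_t^\e[\wt\ell^{\,\otimes r}]$ by $e^4r!\,b_{m_0}^r$. These bounds pass to $\sP_t$.

Suppose that $f=\sA[\wt\ell^{\,\otimes2}]$ and $f'=\sA'[\ell^{\otimes2}]$ belong to $L^2$. Write $*_1$ for convolution in the first occupation variable. Then, uniformly in $a$,
\[
\sA\otimes\sA'\big[(J^\eta(a)-J^{\eta'}(a))^2\big]\le2\lambda^2\|f\|_2\,\|(p_\eta-p_{\eta'})*_1f'\|_2\longrightarrow0\qquad(\eta,\eta'\to0).
\]
Thus $J_{ij}^\eta$ converges in $L^2$ under any finite product of measures $\sP_t$ and $\sN_v$, which may come from different limit families. The same estimate shows that the limit $J_{ij}$ does not depend on $p$. It is $\lambda$ times the \emph{intersection local time} of the pieces $i$ and $j$.

Whenever $J_{12}^\eta$ converges in measure under $\sA\otimes\sA'$, we define $\sA\star\sA'$ as the limit of $\sA\star_\eta\sA'$ in total variation. Since $J^\eta$ is additive under concatenation, $\star$ is defined, bilinear and associative on all finite $\star$-products of the measures above. Its unit $\one$ is the unit mass at the path of duration zero.

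\subsection{Gibbs relation}

\begin{theorem}\label{thm:gibbs}
Under Hypothesis (I), every limit family satisfies
\begin{equation}\label{gibbs}
\sP_{s+t}=\sP_s\star\sP_t\qquad\text{for all }s,t\ge0 .
\end{equation}
Thus, under $\nu_{s+t}$, the pieces before and after time $s$ have a joint law proportional to $e^{-J_{12}}\nu_s\otimes\nu_t$. For $s=t>0$ these two pieces are not independent.
\end{theorem}

\begin{proof}
We take $m=m_0$ and write $\sM^\e$, $G^\e$, $b$, $\Gamma^\e$ and $\rho^\e$ for $\sM^\e_{m_0}$, $G^\e_{m_0}$, $b_{m_0}$, $G^\e_{m_0,3}$ and $\rho^\e_{m_0,2}$. The limits of the last two are $\Gamma$ and $\rho$. The main point is that the finite number
\[
\sigma=\limsup_{\e\to0}\|\Gamma^\e-\Gamma\|_2
\]
is zero. Let $\Gamma^{\e,\eta}$ be the density of $(x_1,x_2,x_3)$ under $F_\eta\,(\sM^\e)^{\otimes3}$, where $F_\eta=\exp(-\sum_{i<j}J^\eta_{ij})$. By \eqref{cut}, $\Gamma^{\e,\e}=\Gamma^\e$.

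{\bf Step 1.} We show that, for fixed $\eta$, the sequence $\Gamma^{\e,\eta}$ is relatively compact in $L^2$. Regard $F_\eta$ as a function of $(\ell_1,\ell_2,\ell_3;x_1,x_2)$. It is Lipschitz in $(x_1,x_2)$ with constant $C_\eta\sum_{i<j}\tau_i\tau_j$. Adding a measure of mass $\tau'$ to $\ell_i$ changes it by at most $C_\eta\tau'\sum_{j\ne i}\tau_j$.

Let $m>m_0$ and $q=u^\e(m)\le2m$. By \eqref{semigroup}, $\sM^\e=\sM_m^\e+q\,\sM^\e\star_\e\sM_m^\e$. Lemma \ref{lem:mom} therefore gives
\[
\|\sM^\e-q\,\sM^\e\circ\sM_m^\e\|\le m^{-1}+CB(m)^{1/2}.
\]
Replace each of the three factors $\sM^\e$ by $q\,\sM^\e\circ\sM^\e_m$. Then delete from each $\ell_i$ the occupation measure of the short final piece. By \eqref{zprime}, this deletion costs at most $C_\eta q\,\sM_m^\e[\tau]\le 2C_\eta/m$. So, up to an $L^1$ error that tends to zero as $m\to\infty$ uniformly in $\e$, the function $\Gamma^{\e,\eta}(x_1,x_2,x_3)$ equals
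\[
\int F_\eta\big(\ell(\omega^1),\ell(\omega^2),\ell(\omega^3);x_1,x_2\big)\prod_{i=1}^3qG_m^\e\big(x_i-x(\omega^i)\big)\,\sM^\e(d\omega^i).
\]
For fixed $m$, these functions are equicontinuous under translations in $L^1$, by \eqref{Gconv} and the Lipschitz bound. Hence so are the $\Gamma^{\e,\eta}$. Moreover $0\le\Gamma^{\e,\eta}\le(G^\e)^{\otimes3}$, and the right side converges in $L^1\cap L^2$. The Kolmogorov--Riesz theorem gives relative compactness in $L^1$, and the domination then gives it in $L^2$.

{\bf Step 2.} Let $h(x)=\|(p_\e-p_\eta)*_1\rho^\e(x;\cdot,\cdot)\|_{L^2(\R^{2d})}$. By \eqref{rho},
\[
\|h\|_2\le4\|\Gamma^\e-\Gamma\|_2+\|(p_\e-p_\eta)*_1\rho\|_2 ,
\]
so that
\begin{equation}\label{h}
\limsup_{\eta\to0}\ \limsup_{\e\to0}\|h\|_2\le4\sigma .
\end{equation}
Let $\{i,j,l\}=\{1,2,3\}$ with $i<j$, and put $a=x_i+\dots+x_{j-1}$. Under $(J_{ij}^\e-J_{ij}^\eta)^2(\sM^\e)^{\otimes3}$, the vector $(x_1,x_2,x_3)$ has the density
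\begin{equation}\label{hh}
\lambda^2G^\e(x_l)\int\prod_{n=1}^2(p_\e-p_\eta)(a+y_n'-y_n)\,\rho^\e(x_i;y)\rho^\e(x_j;y')\,dydy'\le\lambda^2G^\e(x_l)h(x_i)h(x_j).
\end{equation}
To get the inequality, integrate first in $y_1$ and $y_2'$, and then use the Cauchy--Schwarz inequality and the symmetry of $\rho^\e$.

We have $|F_\e-F_\eta|\le\sum_{i<j}|J^\e_{ij}-J^\eta_{ij}|$. The Cauchy--Schwarz inequality, conditionally on the displacements, gives
\[
|\Gamma^\e-\Gamma^{\e,\eta}|^2\le3\lambda^2\,G^\e(x_1)G^\e(x_2)G^\e(x_3)\sum_{i<j}G^\e(x_l)h(x_i)h(x_j).
\]
Integrating and using \eqref{bm}, we find $\|\Gamma^\e-\Gamma^{\e,\eta}\|_2\le3\lambda b^2\|h\|_2\le12a_0\|h\|_2$.

Since $\Gamma^\e\to\Gamma$ weakly, Step 1 and the weak lower semicontinuity of the norm give $\sigma\le2\limsup_\e\|\Gamma^\e-\Gamma^{\e,\eta}\|_2$ for every $\eta$. By \eqref{h}, $\sigma\le96a_0\sigma$. Hence $\sigma=0$.

{\bf Step 3.} Let $f_{\e,\eta}(s,t)=\sP_s^\e\otimes\sP_t^\e\big[1\wedge|J_{12}^\e-J_{12}^\eta|\big]$. By \eqref{hh},
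\[
(\sM^\e)^{\otimes2}\big[(J_{12}^\e-J_{12}^\eta)^2;\ |x_1|,|x_2|\le K\big]\le CK^d\|h\|_2^2 .
\]
By \eqref{Gconv}, the complementary event has uniformly small mass when $K$ is large. So \eqref{h} shows that $\iint f_{\e,\eta}\,dsdt\to0$ as first $\e\to0$ and then $\eta\to0$.

The functions $f_{\e,\eta}$ are equicontinuous. Indeed, by \eqref{tv} and \eqref{ren}, a small increase of $s$ or $t$ amounts, up to a uniformly small error, to attaching an independent short piece at the outer end. By \eqref{first}, this changes $J_{12}^\e$ and $J_{12}^\eta$ by a uniformly small amount in $L^1$. Therefore $f_{\e,\eta}(s,t)\to0$ in the same iterated limit, for all $s$ and $t$.

For a continuous function $\phi$ of finitely many coordinates with $|\phi|\le1$,
\[
\big|\sP_{s+t}^\e[\phi]-(\sP_s^\e\star_\eta\sP_t^\e)[\phi]\big|\le f_{\e,\eta}(s,t).
\]
For fixed $\eta$, the function $J_{12}^\eta$ is continuous on pairs of paths of durations $s$ and $t$. Letting $\e\to0$ and then $\eta\to0$ proves \eqref{gibbs}.

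{\bf Step 4.} Suppose that the two halves are independent under $\nu_{2t}$. Then, $\nu_t\otimes\nu_t$-almost surely, $J_{12}$ is the sum of a function of $\omega^1$ and a function of $\omega^2$. So it vanishes after centering in each variable. By time reversal and symmetry, $\ell$ and $\wt\ell$ have the same law under $\nu_t$. The doubly centered $J_{12}$ therefore has second moment
\[
\lambda^2\big\|\nu_t[\ell^{\otimes2}]-\nu_t[\ell]^{\otimes2}\big\|_2^2 ,
\]
as one sees by computing with $J_{12}^\eta$ and letting $\eta\to0$. Hence $\ell$ is deterministic under $\nu_t$.

For $0<s<t$, \eqref{gibbs} shows that $\ell_1+\ell_2(\cdot-x_1)$ is then deterministic under $\nu_s\otimes\nu_{t-s}$. Fixing $\omega^1$ shows that $\ell_2$ is deterministic. As $s$ is arbitrary, so is $\ell_1$, and therefore so is $x_1$. By symmetry $x_1=0$. Thus $\ell=t\delta_0$ under $\nu_t$, which contradicts $\nu_t[\ell]\in L^2$.
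\end{proof}

\section{Convergence of the polymer measures}\label{sec:unique}

\subsection{Uniqueness of the limit}

\begin{hypothesis}[II]
\[\int_{\R^d}\frac{\log^2(2+\Psi(\xi))}{(1+\Psi(\xi))^2}\,d\xi<\infty .\]
\end{hypothesis}

\begin{remark}
For the Edwards model with $\Psi(\xi)=|\xi|^\alpha$, both hypotheses read $\alpha>d/2$. For $\Psi(\xi)=\sum_j|\xi_j|^{\alpha_j}$, both read $\sum_j1/\alpha_j<2$. If $\Psi(\xi)\asymp|\xi|^{d/2}\log^c|\xi|$ at infinity, then (I) reads $c>1/2$ and (II) reads $c>3/2$.
\end{remark}

\begin{theorem}\label{thm:unique}
Let $\gamma=\lambda\delta_0$ with $\lambda>0$, and assume Hypothesis (II). For every $T>0$, as $\e\to0$, the measures $\nu_T^\e$ converge weakly in the Skorokhod topology, and $Z_T^\e/(Z_1^\e)^T$ converges to a finite positive number. The limits do not depend on $p$, and they have the properties stated in Theorem \ref{thm:gibbs}.
\end{theorem}

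\begin{proof}
Let $(\sP_t)$ and $(\sP_t')$ be limit families, possibly for different mollifiers. Objects attached to the second family carry a prime. It suffices to prove that the two families are equal. For large $m$ put
\begin{equation}\label{theta}
b=b_m,\qquad R=\lceil\log m\rceil,\qquad\theta=16R^2\lambda b^2=64R^2B(m).
\end{equation}
For $m\ge3$ we have $Q_m\log m\le\log(3+\Psi)/(3+\Psi)$. By Hypothesis (II) and dominated convergence, $\theta\to0$ as $m\to\infty$. Consequently $\theta^{R/2}$ and $(2\theta)^R$ tend to zero faster than any power of $1/m$. Proposition \ref{prop:skeleton} below shows that, for large $m$,
\begin{equation}\label{close}
\|G_{m,n}-G'_{m,n}\|_2\le CR(2\theta)^Rb^n,\qquad1\le n\le R .
\end{equation}

{\bf Step 1.} Let $d_m$ be the value of $u(m)$ for the second family minus its value for the first. Exchanging the families if necessary, we let $m\to\infty$ along a sequence on which $d_m\ge0$. Fix $n$ and $v_1,\dots,v_n\ge1$. We also allow the case $n=1$, $v_1=0$. For large $m$ the numbers $q_i=u(m)-v_i$ lie in $[0,2m]$. Put
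\[
\sA_i=\sN_{v_i}=e^{q_i\tau}\sM_m,\qquad\sA_i'=\sN'_{v_i+d_m}=e^{q_i\tau}\sM_m' .
\]
By \eqref{gibbs}, $\sA_i=(\one+q_i\sA_i)\star\sM_m$ and $\sA_i'=\sM_m'\star(\one+q_i\sA_i')$. This gives the resolvent identity
\begin{equation}\label{resolvent}
\sA_i-\sA_i'=(\one+q_i\sA_i)\star(\sM_m-\sM_m')\star(\one+q_i\sA_i').
\end{equation}
For fixed $k_1,\dots,k_n\in\R^d$ let
\[
S=\sA_1\otimes\dots\otimes\sA_n\Big[\exp\Big(i\sum_jk_j\cdot x_j-\sum_{j<l}J_{jl}\Big)\Big],
\]
and define $S'$ in the same way from the $\sA_j'$. We shall prove that $S-S'\to0$.

Replace the factors one at a time and use \eqref{resolvent}. This writes $S-S'$ as a sum of $n$ terms. In the $i$-th term, call the piece integrated against $\sM_m-\sM'_m$ the middle piece. Join all pieces before it into one path $\omega^-$, and all pieces after it into one path $\omega^+$. With their internal interactions included, these paths have the laws
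\[
\sL=\sA_1\star\dots\star\sA_{i-1}\star(\one+q_i\sA_i),\qquad\sL'=(\one+q_i\sA_i')\star\sA_{i+1}'\star\dots\star\sA_n' .
\]
By \eqref{gibbs}, $\sN_1^{\star j}=\int_0^\infty e^{-t}\frac{t^{j-1}}{(j-1)!}\sP_tdt\le\sN_0$ for $j\ge1$. Hence
\begin{equation}\label{outer}
\sL\le\one+3m\,\sM_{m_0},\qquad\sL'\le\one+3m\,\sM'_{m_0},
\end{equation}
and both measures have mass at most $4m$.

Replace the three interactions among $\omega^-$, the middle piece and $\omega^+$ by their approximations $J^\eta$. This is permitted because the bounds below are uniform in $\eta$. The phase and the interaction between $\omega^-$ and $\omega^+$ depend on the middle piece only through its displacement $x$, and they contribute a factor of modulus at most one. Thus the $i$-th term is bounded by
\begin{equation}\label{term}
\iint\sL(d\omega^-)\,\sL'(d\omega^+)\int_{\R^d}\big|(\sM_m-\sM_m')[e^{-Y};\,x\in dx]\big| .
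\end{equation}
Here $Y=\int V_x\,d\ell$ is the interaction of the middle piece with the other two, and
\[
V_x(y)=\big(\gamma_\eta*\wt\ell(\omega^-)\big)(y)+\big(\gamma_\eta*\ell(\omega^+)\big)(y-x)\ge0 .
\]

{\bf Step 2.} We estimate \eqref{term}. Averaging the last inequality of \eqref{key} over $|k|\le1/K$, we see that the region $|x|>K$ contributes at most
\begin{equation}\label{err1}
16m^2(G_m+G_m')(|x|>K)\le C\sup_{|k|\le1/K}\Psi(k).
\end{equation}
On $|x|\le K$ we use $|e^{-Y}-\sum_{r<R}(-Y)^r/r!|\le Y^R/R!$. Note that $2\lambda b_{m_0}Rb\le\theta^{1/2}$, by \eqref{bm} and \eqref{theta}.

For the remainder, split $Y$ into its two summands. By \eqref{occ}, \eqref{outer} and the Cauchy--Schwarz inequality, it contributes at most
\begin{equation}\label{err2}
Cm^2\,\frac{(2\lambda)^R}{R!}\,(R!\,b_{m_0}^R)(R!\,b^R)\le Cm^2\theta^{R/2}.
\end{equation}
For the term of order $r<R$, expand $\prod_{j\le r}V_x(y_j)$ into $2^r$ products. By \eqref{occ} and \eqref{outer},
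\[
\sup_x\Big\|\sL\otimes\sL'\Big[\prod_{j=1}^rV_x(y_j)\Big]\Big\|_{L^2(dy)}\le16m^2\,r!\,(2\lambda b_{m_0})^r .
\]
By \eqref{rho} and \eqref{close}, $\|\rho_{m,r}-\rho'_{m,r}\|_2\le Cr!\,R(2\theta)^Rb^{r+1}$. The Cauchy--Schwarz inequality in $(x,y)$ now bounds the sum of these terms by
\begin{equation}\label{err3}
CK^{d/2}m^2R(2\theta)^R\sum_{r<R}r!\,(2\lambda b_{m_0}b)^r\le CK^{d/2}m^2R(2\theta)^R\sum_{r\ge0}\theta^{r/2}.
\end{equation}
As $m\to\infty$, the bounds \eqref{err2} and \eqref{err3} tend to zero. Letting $K\to\infty$ in \eqref{err1}, we obtain $S-S'\to0$.

{\bf Step 3.} Take first $n=1$, $v_1=0$ and $k_1=0$. Then $\sN'_{d_m}[1]\to\sN_0[1]=1/m_0=\sN_0'[1]$, so $d_m\to0$. For general $n$, \eqref{gibbs} shows that $S$ is the Laplace transform at $(v_1,\dots,v_n)$ of the bounded continuous function
\[
(t_1,\dots,t_n)\longmapsto\sP_{s_n}\Big[\exp\Big(i\sum_jk_j\cdot(\omega_{s_j}-\omega_{s_{j-1}})\Big)\Big],\qquad s_j=t_1+\dots+t_j .
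\]
Since $d_m\to0$, the number $S'$ tends to the corresponding transform for the second family. The two transforms thus agree on $[1,\infty)^n$. Hence $\sP_T$ and $\sP_T'$ have the same finite-dimensional distributions for every $T$.
\end{proof}

\subsection{Skeleton expansion}

It remains to prove \eqref{close}. A \emph{diagram} consists of nodes $0,\dots,n$, of the $n$ \emph{lines} between consecutive nodes, and of disjoint pairs of nodes called \emph{chords}. Nodes that belong to no chord are \emph{free}. There are two kinds of \emph{roots}. The \emph{chain} with $n$ lines has no chords. The \emph{lace} of order $N$ has the $2N-1$ lines and the $N$ chords $\{r_j,s_j\}$ that appear in \eqref{lace}.

To \emph{pinch} two different lines is to insert a new node in each of them and to join the new nodes by a chord. For a given root, let $\fD_r$ list, with multiplicity, the results of $r$ successive pinchings. We call these diagrams the \emph{descendants} of the root. If they have at most $4R$ lines, then
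\begin{equation}\label{count}
\#\fD_r\le(4R)^{2r}.
\end{equation}

Give each line $e$ a displacement $x_e\in\R^d$, and place node $0$ at the origin. The \emph{output} is the total displacement if the root is a lace. It is the vector of increments between consecutive free nodes if the root is a chain. For a chord $c$ let $y_c$ be the position of its right node minus that of its left node. Define $\cD^\e[G]$ as the law of the output under
\[
\prod_c\gamma_\e(y_c)\prod_eG(x_e)\,dx .
\]

The \emph{graph} of a diagram has the chords and the free nodes as vertices, and the lines as edges. Let $v$ collect the positions of the free nodes and of the left nodes of the chords, the vertex of node $0$ being fixed at the origin. The change of variables $x\mapsto(v,y)$ preserves Lebesgue measure. In the new variables, $x_e$ is the difference of the values of $v$ at the two ends of $e$, plus a linear function of $y$. For functions $g=(g_e)$ and fixed $y$, let $\cD_y[g]$ be the law of the output under $\prod_eg_e(x_e)\,dv$. For a diagram with $j$ chords,
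\begin{equation}\label{Dy}
\cD^\e[G]=\lambda^j\int\cD_y[G]\prod_cp_\e(y_c)\,dy .
\end{equation}

\begin{proposition}\label{prop:skeleton}
Assume Hypothesis (I), and let $b$, $R$ and $\theta$ be given by \eqref{theta} with $m\ge\max\{m_0,3\}$. There is a constant $\theta_0>0$ such that any two limit families satisfy \eqref{close} whenever $\theta\le\theta_0$.
\end{proposition}

\begin{proof}
We use Lemmas \ref{lem:expand} and \ref{lem:trees} below. We fix $m$, omit it from the notation, and assume $\theta\le1/4$.

{\bf Step 1.} Put $G^{(k)}(x)=(1-\cos k\cdot x)G(x)$, and define $G^{\e,(k)}$ likewise. By \eqref{Phibound} and Lemma \ref{lem:trig}, the Fourier transform of $G^{\e,(k)}$ is bounded by $C\Psi(k)(Q^2+Q_+^2+Q_-^2)$, which is integrable. Hence these functions have uniformly continuous versions, and
\begin{equation}\label{Gk}
\|G^{\e,(k)}\|_\infty\le C\Psi(k)b^2,\qquad\|G^{\e,(k)}-G^{(k)}\|_\infty\to0 .
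\end{equation}
Also $\Phi^\e\to\Phi:=1/\wh G-m-\Psi$ pointwise, and $\Phi\prec\frac14\Psi$.

We have $G^{(k)}(0)=0$. Otherwise $k\ne0$ and $G(x)\ge c\,(k\cdot x)^{-2}$ near the origin with $c>0$, which is impossible for an integrable function. Therefore
\[
\Phi_1^\e(k)=\lambda\int p_\e\,G^{\e,(k)}\longrightarrow0 .
\]

Let $\cD$ be a descendant of a lace of order $N\ge2$. Suppose it has $j$ chords, and thus $2j-1$ lines. By \eqref{cos},
\begin{equation}\label{dominate}
\Big(1-\cos k\cdot\sum_ex_e\Big)\prod_eG^\e(x_e)\le2j\sum_{e_0}G^{\e,(k)}(x_{e_0})\prod_{e\ne e_0}G^\e(x_e).
\end{equation}
Lemma \ref{lem:trees}(i) and \eqref{Gk} then give
\begin{equation}\label{phiD}
\phi_\cD^\e(k):=\int(1-\cos k\cdot x)\,\cD^\e[G^\e](dx)\le Cj^2(\lambda b^2)^j\Psi(k).
\end{equation}
Let $\e\to0$ and $y\to0$. The left side of \eqref{dominate} converges locally in measure in $v$, by \eqref{Gconv} and because no line is a loop. The right side converges in $L^1(dv)$, by Lemma \ref{lem:trees}(i), \eqref{Gconv} and \eqref{Gk}. By the generalized dominated convergence theorem and \eqref{Dy},
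\[
\phi_\cD^\e(k)\longrightarrow\phi_\cD(k):=\lambda^j\int(1-\cos k\cdot x)\,\cD_0[G](dx).
\]

Apply Lemma \ref{lem:expand} to $\Pi_N^\e$ for $2\le N\le R$, and bound its remainders by \eqref{count} and \eqref{phiD}. For $N>R$ use \eqref{Phibound}. In the limit $\e\to0$, Lemma \ref{lem:trig}(i) gives
\begin{equation}\label{Phiexp}
\Phi-\sum_{N=2}^R(-1)^N\sum_{r<R}\ \sum_{\cD\in\fD_r}c_\cD\phi_\cD\ \prec\ C\sum_{j>R}j^2\theta^j\,\Psi\le C(2\theta)^R\Psi,
\end{equation}
where $\fD_r$ refers to the lace of order $N$. The same relation, with the same coefficients, holds for the second family.

{\bf Step 2.} Let $\delta\le\frac12$ be the least number such that $\Phi-\Phi'\prec\delta\Psi$. Then $|\wh G-\wh G'|\le4\delta Q$. Apply \eqref{second} to $\wh G$ and to $\wh G'$, and compare the factors one by one. This gives
\begin{equation}\label{diff}
\|G-G'\|_2\le2\delta b,\qquad\|G^{(k)}-G'^{(k)}\|_\infty\le C\delta\,\Psi(k)b^2 .
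\end{equation}
In $\cD_0[G]-\cD_0[G']$ change one line at a time. Then use \eqref{cos} and Lemma \ref{lem:trees}(i), taking for $e_0$ the line that carries the cosine. By \eqref{diff} and Lemma \ref{lem:trig}(i),
\[
\phi_\cD-\phi'_\cD\prec Cj^3(\lambda b^2)^j\delta\,\Psi .
\]
There are at most $j$ pairs $(N,r)$ with $N+r=j$. So \eqref{count} and \eqref{Phiexp} give
\[
\delta\le C\delta\sum_{j\ge2}j^4\theta^j+C(2\theta)^R .
\]
If $\theta_0$ is small enough, it follows that $\delta\le C(2\theta)^R$.

{\bf Step 3.} Let $n\le R$. By \eqref{cut}, Lemma \ref{lem:expand} applies to $G^\e_{m,n}$, with the chain of $n$ lines as root. For $\cD\in\fD_r$, Lemma \ref{lem:trees}(ii) gives $\|\cD^\e[G^\e]\|_2\le(\lambda b^2)^rb^n$. Together with \eqref{Gconv}, \eqref{Dy} and the continuity of translations, it also gives $\cD^\e[G^\e]\to\lambda^r\cD_0[G]$ in $L^2$. Since $G^\e_{m,n}\to G_{m,n}$ weakly,
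\[
\Big\|G_{m,n}-\sum_{r<R}\ \sum_{\cD\in\fD_r}c_\cD\lambda^r\cD_0[G]\Big\|_2\le\theta^Rb^n .
\]
Subtract the same expansion for the second family. Each diagram has at most $3R$ lines, so Lemma \ref{lem:trees}(ii) and \eqref{diff} yield
\[
\|G_{m,n}-G'_{m,n}\|_2\le\Big(6R\delta\sum_{r<R}\theta^r+2\theta^R\Big)b^n\le CR(2\theta)^Rb^n .\qedhere
\]
\end{proof}

We end with the two lemmas used in this proof. For a diagram $\cD$ with $n$ lines and numbers $a=(a_{ij})_{i<j}$ in $[0,1]$, let $\Lambda(\cD,a)$ be the law of the output under
\[
\prod_c\gamma_\e(y_c)\,\exp\Big(-\sum_{i<j}a_{ij}J^\e_{ij}\Big)\,(\sM_m^\e)^{\otimes n}.
\]

\begin{lemma}\label{lem:expand}
For a root $\cD_*$ and any such $a$, there are numbers $c_\cD\in[-1,1]$, depending only on $\cD_*$, $a$ and the sequence of pinchings, such that for every $R\ge1$
\[
\Big|\Lambda(\cD_*,a)-\sum_{r<R}\ \sum_{\cD\in\fD_r}c_\cD\,\cD^\e[G_m^\e]\Big|\le\sum_{\cD\in\fD_R}\cD^\e[G_m^\e]
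\]
as measures.
\end{lemma}
\begin{proof}
Use $e^{-Y}=1-\int_0^1Ye^{-sY}ds$ with $Y=\sum a_{ij}J^\e_{ij}$. In the term with the factor $J^\e_{ij}$, cut the pieces $i$ and $j$ at the two integration times by \eqref{cut}. This gives
\[
\Lambda(\cD,a)=\cD^\e[G_m^\e]-\sum_{i<j}a_{ij}\int_0^1\Lambda(\cD^{ij},a^{ij,s})\,ds ,
\]
where $\cD^{ij}$ is obtained by pinching the lines $i$ and $j$. The new coefficient is $1$ between the two halves of a pinched line. It is $sa_{i'j'}$ between lines that come from different old lines $i'<j'$. So all new coefficients lie in $[0,1]$. Iterate $R$ times, and use $0\le\Lambda(\cD,a)\le\cD^\e[G_m^\e]$ in the last generation.
\end{proof}

\begin{lemma}\label{lem:trees}
The following bounds hold for every $y$.

{\rm (i)} In a descendant of a lace of order $N\ge2$, no line is a loop of the graph, and for every line $e_0$,
\[
\int\prod_e|g_e(x_e)|\,dv\le\|g_{e_0}\|_\infty\prod_{e\ne e_0}\|g_e\|_2 .
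\]

{\rm (ii)} For a descendant of a chain, $\|\cD_y[g]\|_2\le\prod_e\|g_e\|_2$.
\end{lemma}
\begin{proof}
We split the edges into two spanning trees. The splitting needed for (i) is an instance of the theorem of Tutte and Nash-Williams \cite{Tut,NW}, but a direct induction covers both parts.

In the graph, a pinching subdivides two edges $e,f$ and identifies the two new vertices. A partition of the edges into two spanning trees survives this operation. If $e$ and $f$ lie in different trees, subdivide each in its own tree. If they lie in the same tree, that tree acquires exactly one cycle, which passes through the new vertex. Move an edge of this cycle at the new vertex to the other tree, where it attaches the new vertex as a leaf.

For (ii), start with $T_1$ equal to the whole chain and $T_2$ empty. Here $T_2$ is regarded as a spanning tree of the graph in which all free nodes are identified. The argument just given preserves this structure. By the Cauchy--Schwarz inequality in the chord variables $v_{\rm ch}$,
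\[
|\cD_y[g]|^2\le\int\prod_{e\in T_1}g_e(x_e)^2\,dv_{\rm ch}\ \int\prod_{e\in T_2}g_e(x_e)^2\,dv_{\rm ch}.
\]
Integrating from the leaves, the second factor equals $\prod_{T_2}\|g_e\|_2^2$. The integral of the first factor over the free nodes equals $\prod_{T_1}\|g_e\|_2^2$. This proves (ii).

For (i), add a closing edge from the last node to node $0$. The closed lace of order one is a single vertex with two loops. The closed lace of order $N+1$ is obtained from that of order $N$ by pinching the last line and the closing edge. So every closed descendant of a lace comes from the one-vertex graph by pinchings.

We claim that, after any two edges of such a graph are deleted, the remaining edges split into two spanning trees. This is trivial for one vertex. Suppose it holds before $e$ and $f$ are pinched, and distinguish three cases.
\begin{itemize}
\item If none of the four new edges is deleted, use the argument above.
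\item If exactly one is deleted, say a half of $e$, apply the induction hypothesis to $e$ and the other deleted edge. Subdivide $f$ in its tree, and give the remaining half of $e$ to the other tree.
\item If two new edges are deleted, apply the induction hypothesis to $e$ and $f$. Give one of the two remaining new edges to each tree.
\end{itemize}
This proves the claim. Now delete the closing edge and $e_0$. The Cauchy--Schwarz inequality, applied to the products over the two trees, gives the bound in (i). Every line lies in one of the trees for some choice of $e_0$, so no line is a loop.
\end{proof}

\end{document}
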